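\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}{Remark}[section]
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The nonlinear Jeans instability for the Einstein--Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

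\begin{abstract}
We establish the fully nonlinear Jeans instability, without symmetry, for the Einstein--Euler equations on $\Tb^3$ with the polytropic equation of state
\[
p=K\rho^{1+\frac1n}.
\]
Let $0<n<3$, and perturb the expanding flat FLRW solution in any direction outside a subspace of infinite codimension. If the perturbation is small enough, the density contrast exceeds any prescribed bound. It does so before the contrast predicted by linear theory reaches the spherical collapse value $1.686\ldots$, and the solution approaches a collapsing Newtonian dust flow. Moreover, there are perturbations of arbitrarily small size $\epsilon$ whose maximal development contains an incomplete timelike geodesic of length $O(\epsilon^{-3/2})$. These results prove a conjecture of Bernhardt, Fajman and Wyatt, who obtained stability for $n>3$. At the critical index $n=3$, which they left open, we show that the FLRW solution is stable if the total rest mass is below the Jeans mass $(32\pi^2K/3)^{3/2}$, and unstable if it is above.

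\medskip
\noindent\textbf{Keywords:} Jeans instability, Einstein--Euler equations, Einstein--de Sitter universe, Newtonian limit, geodesic incompleteness

\medskip
\noindent\textbf{Mathematics Subject Classification:} Primary 35Q76; Secondary 35B35, 83C75, 83F05
\end{abstract}
\maketitle

\section{Introduction}

Let $K,n,L$ be positive constants and $\Tb^3=(\mathbb R/L\mathbb Z)^3$. In units with $8\pi G=c=1$, we study spacetimes with Cauchy surface $\Tb^3$ that solve
\begin{equation}\label{EE}
\mathrm{Ric}(\tilde g)-\tfrac12R(\tilde g)\tilde g=(\rho+p)\,\tilde u\otimes\tilde u+p\,\tilde g,\qquad \tilde g(\tilde u,\tilde u)=-1,\qquad p=K\rho^{1+\frac1n}.
\end{equation}
Solutions are required to have $\rho>0$ and $c_s^2:=dp/d\rho<1$. The rest mass density $\sigma=\rho(1+K\rho^{1/n})^{-n}$ satisfies $\tilde\nabla_\mu(\sigma\tilde u^\mu)=0$. With $z=K\sigma^{1/n}$,
\begin{equation}\label{eos}
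\rho=\frac{\sigma}{(1-z)^{n}},\qquad p=\frac{z\rho}{1-z},\qquad c_s^2=\Bigl(1+\frac1n\Bigr)\frac z{1-z},\qquad \mathfrak h:=\frac{\rho+p}\sigma=\frac1{(1-z)^{n+1}}\ge1 .
\end{equation}
Our aim is to decide whether small inhomogeneities of an expanding solution of \eqref{EE} grow into nonlinear structures.

\begin{remark}[Motivations]
The linear theory of Jeans \cite{Jeans}, Lifshitz \cite{Lifshitz} and Bonnor \cite{Bonnor} predicts that the density contrast grows like $t^{2/3}$. That theory ceases to apply when the contrast is of order one, which is when structures begin to form. The lack of a nonlinear theory was pointed out by Rendall \cite{Rendall}. It motivates the work of Liu \cite{Liu24}, who treats a scalar wave equation as a model for the Euler--Poisson and Einstein--Euler systems. For \eqref{EE} itself, Bernhardt, Fajman and Wyatt \cite{BFW} proved that structures do \emph{not} form from small data if $n>3$. In \cite[Remark 1.3]{BFW} they conjecture instability for $0<n<3$ and ask what happens at $n=3$. We address both questions, and assume $0<n\le3$ from now on.
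\end{remark}

\subsection{Reference solutions}\label{s:ref}

\subsubsection{The FLRW solution}
The expanding, spatially flat FLRW solution is
\[
\tilde g=a(\eta)^2(-d\eta^2+dx^2),\qquad \tilde u=a^{-1}\partial_\eta,\qquad \bar\sigma=12a^{-3},\qquad 3\cH^2=a^2\bar\rho,\qquad \cH:=a'/a>0 .
\]
The number $12$ is a normalization, reached by rescaling $(\eta,x)$. The total rest mass is $M=12L^3$. Since $(\sqrt a)'=(1-\bar z)^{-n/2}$, the origin of $\eta$ can be chosen so that
\begin{equation}\label{bg}
\eta^{-2}a=1+O(\eta^{-2}),\quad \eta\cH=2+O(\eta^{-2}),\quad \bar\kappa^2:=\eta^2\bar c_s^2=C\eta^{2-6/n}(1+O(\eta^{-2})).
\end{equation}
These expansions can be differentiated. The proper time is $t\sim\eta^3/3$. Put $\kappa_*=\lim_{\eta\to\infty}\bar\kappa$ and
\begin{equation}\label{omega}
\omega:=6-\kappa_*^2\Bigl(\frac{2\pi}L\Bigr)^2=\begin{cases}6,&n<3,\\ 6\bigl(1-(M_J/M)^{2/3}\bigr),&n=3,\end{cases}\qquad M_J:=\Bigl(\frac{32\pi^2K}3\Bigr)^{3/2}.
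\end{equation}
If $\omega>0$, let $\lambda>0$ solve $\lambda^2+\lambda=\omega$. In particular $\lambda=2$ for $n<3$.

Fix an integer $k\ge8$ and a time $\eta_0$ at which $\bar c_s<1$. An initial datum is a pair $d$ consisting of a metric and a second fundamental form on $\{\eta=\eta_0\}$. We measure it in $\cX=H^{k+2}\times H^{k+1}$, and $\bar d$ denotes the FLRW datum. Because $\bar\rho>0$, the inverse function theorem shows that the constraint equations determine $(\rho,\tilde u)\in H^k$ as a smooth function of $d$ near $\bar d$. Thus every $d$ near $\bar d$ is admissible. All data for \eqref{EE} are taken smooth, and we write $\epsilon=\|d-\bar d\|_\cX$. We describe solutions in the wave coordinates of \S\ref{s:gauge} by
\begin{equation}\label{var}
\begin{gathered}
g=a^{-2}\tilde g,\qquad h^{\mu\nu}=g^{\mu\nu}-\mathrm{diag}(-1,1,1,1),\qquad u=a\tilde u,\qquad v^i=u^i/u^0,\qquad w=\eta v,\\
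q=\log(\sigma/\bar\sigma),\qquad \varrho=e^q-1 .
\end{gathered}
\end{equation}
The function $\varrho$ is the \emph{density contrast}.

\subsubsection{The linear growing mode}
We quote the following from linear theory \cite{Bardeen}, \cite[\S7.3]{Mukhanov}. Consider the solution of the linearized equations with datum $\dot d\in\cX$, and let $\dot q,\dot u_i$ be its fluid variables. The comoving contrast $\varrho_{\rm com}=\dot q-\av{\dot q}-3\cH\Delta^{-1}\partial_i\dot u_i$ is gauge invariant. The Bardeen potential $\Phi=\frac12a^2(\bar\rho+\bar p)\Delta^{-1}\varrho_{\rm com}$ solves
\[
\Phi''+3(1+\bar c_s^2)\cH\Phi'-\bar c_s^2\Delta\Phi+\bigl(2\cH'+(1+3\bar c_s^2)\cH^2\bigr)\Phi=0 ,
\]
and every mean-zero solution of this equation arises in this way. For a Fourier mode $\xi\ne0$ and $s=\log\eta$, the equation is an exponentially decaying perturbation of $\partial_s^2\hat\Phi+5\partial_s\hat\Phi+\kappa_*^2|\xi|^2\hat\Phi=0$. Hence, if $\omega>0$, the limit
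\begin{equation}\label{T}
\cT\dot d:=\lim_{\eta\to\infty}\eta^{-\lambda}\varrho_{\rm com}(\eta)
\end{equation}
exists mode by mode. For $n<3$ every Fourier coefficient of $\cT\dot d$ with $\xi\neq0$ is a nonzero functional of $\dot d$. For $n=3$ this holds exactly for the six modes with $|\xi|=2\pi/L$. So $\ker\cT$ has infinite codimension in the first case, and codimension six in the second. Lemma \ref{l:mode} shows that $\cT:\cX\to H^{k-1}$ is bounded.

\subsubsection{The Newtonian growing solutions}
In a logarithmic time $\tau$, Newtonian dust in the Einstein--de Sitter universe obeys
\begin{equation}\label{dust}
\cD q+\dv w=0,\qquad \cD w+w+6\nabla\Delta^{-1}\varrho=0,\qquad \cD=\partial_\tau+w\cdot\nabla,\quad \varrho=e^q-1 .
\end{equation}
A \emph{growing solution with amplitude $\varrho_1$} is a solution in $C((-\infty,\tau_*);H^{k-1}\times H^k)$, with $\tau_*$ maximal, such that as $\tau\to-\infty$
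\begin{equation}\label{grow}
\|q\|_{H^{k-1}}+\|w\|_{H^k}=O(e^{2\tau}),\qquad e^{-2\tau}(q,-\dv w)\to(\varrho_1,2\varrho_1)\ \text{ in }L^2 .
\end{equation}
We prove in Appendix \ref{s:dust} that it is unique. We also prove that if $\varrho_1\ne0$, then its density becomes unbounded as $\tau\to\tau_*$, and
\[
e^{2\tau_*}\max\varrho_1\le\delta_c:=\tfrac35\bigl(\tfrac{3\pi}2\bigr)^{2/3}=1.686\ldots .
\]

\subsection{Main Theorems}
The proofs are given in \S\ref{s:proofs}. Constants may depend on $n,K,L,k,\eta_0$.

\begin{theorem}[Nonlinear Jeans instability]\label{t:1}
Let $0<n<3$. There are $C,\delta>0$ such that the following hold.
\begin{enumerate}
\item (Linear stage) If $\epsilon$ is small, the solution exists as long as $\epsilon\eta^2\le\delta$, and there
\[
\|\varrho\|_{H^{k-1}}+\|w\|_{H^k}\le C\epsilon\eta^2 .
\]
\item (Arbitrarily large contrast) For all $\theta,\Omega>0$ there is $\epsilon_0>0$ with this property. Suppose $0<\epsilon\le\epsilon_0$ and
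\begin{equation}\label{cone}
\|\cT(d-\bar d)\|_{L^2}\ge\theta\epsilon .
\end{equation}
Then there is a time $\eta_\star$ such that the solution is smooth on $[\eta_0,\eta_\star]\times\Tb^3$, satisfies $|h|\le1/\Omega$ there, and
\[
\max_{\Tb^3}\varrho(\eta_\star,\cdot)\ge\Omega,\qquad \eta_\star^2\max_{\Tb^3}\cT(d-\bar d)<\delta_c .
\]
\item (Newtonian limit) Let $\epsilon_j=\|d_j-\bar d\|_\cX\to0$ and $(d_j-\bar d)/\epsilon_j\rightharpoonup\dot d$ weakly in $\cX$, with $\cT\dot d\ne0$. Then the growing solution $(q,w)$ with amplitude $\cT\dot d$ exists. Define $\tau$ on the $j$th spacetime by $e^{2\tau}=\epsilon_j\eta^2$, and let $\tau_2<\tau_*$. For large $j$ the $j$th solution exists up to $\tau=\tau_2$. Moreover $h_j\to0$ uniformly, and
\[
(q_j,w_j)\to(q,w)\quad\text{in }C_{\rm loc}\bigl((-\infty,\tau_2];H^{k-2}\times H^{k-1}\bigr).
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Singularities from small data]\label{t:2}
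Let $0<n<3$. For all small $\varepsilon>0$ there are data $d_\varepsilon$, with $d_\varepsilon-\bar d=O(\varepsilon)$ in every $C^l$ norm, whose maximal globally hyperbolic development is future timelike geodesically incomplete. More precisely, it contains a future inextendible timelike geodesic that starts on the initial surface and has length at most $C\varepsilon^{-3/2}$.
\end{theorem}

\begin{theorem}[The Jeans criterion at the critical index]\label{t:3}
Let $n=3$.
\begin{enumerate}
\item If $M<M_J$ and $\epsilon$ is small, the solution exists for all $\eta\ge\eta_0$ and is future causally geodesically complete. It satisfies
\[
\|h\|_{L^\infty}+\eta^2\|\partial h\|_{H^k}+\|(\varrho,w)\|_{H^k}\le C\epsilon .
\]
As $\eta\to\infty$, we have $(\varrho,w)\to0$ in $H^{k-1}$, and $g$ converges uniformly to $-d\eta^2+\gamma^\infty_{ij}dx^idx^j$ with constant $\gamma^\infty_{ij}$.
\item If $M>M_J$, there is $c>0$ with this property. Let $\theta\in(0,1)$, and suppose that \eqref{cone} holds and $0<\epsilon\le\epsilon_0(\theta)$. Then the solution exists up to the time at which $\epsilon\eta^\lambda=c\theta$, and at that time $\|\varrho\|_{L^2}\ge c\theta^2/2$.
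\end{enumerate}
\end{theorem}

\begin{remark}[Generality]
Theorems \ref{t:1} and \ref{t:3} allow vorticity and gravitational waves. For every smooth $\dot d\notin\ker\cT$, the data $\bar d+\varepsilon\dot d$ satisfy \eqref{cone} with a fixed $\theta$. The complement of $\ker\cT$ is open and dense.
\end{remark}

\begin{remark}[The growth is not a coordinate effect]
In Theorems \ref{t:1}(2) and \ref{t:3}(2), $h\to0$ uniformly as $\epsilon\to0$. So at the final time, the Lorentzian distance $\mathsf t$ from the initial surface is $(1+o(1))\eta^3/3$. The scalar $\frac34\rho\,\mathsf t^2$, which tends to $1$ on the FLRW solution, then equals $(1+\varrho)(1+o(1))$.
\end{remark}

\begin{remark}[Sharpness and open cases]
The exponent $3/2$ in Theorem \ref{t:2} is optimal by Theorem \ref{t:1}(1). The constant $\delta_c$ is the collapse threshold of a homogeneous ball \cite{GG}. We do not prove that all the solutions in Theorem \ref{t:1} become singular, and we do not identify the singularity in Theorem \ref{t:2}, which we expect to be a shock. The case $n=3$, $M=M_J$ is not treated.
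\end{remark}

\subsection{Related works}
Self-increasing blowup for model wave equations is proved by Liu \cite{Liu22,Liu24} and by Liu and Shi \cite{LS}. Nonlinear growth for Euler--Poisson systems with special symmetry, entropy or source terms is obtained in \cite{Liu23a,Liu23}. The reference ODE of these articles reappears in Appendix \ref{s:dust}, where it serves as a lower barrier along a fluid trajectory.

The stability theorem of \cite{BFW} was anticipated by the numerical work of Fajman and Marshall \cite{FM}, which also indicates a transition near $n=3$. For a linear equation of state and a prescribed expansion, Fajman, Maliborski, Ofner, Oliynyk and Wyatt \cite{FMOOW} study a threshold for the Euler--Poisson system, and Ofner and Oliynyk \cite{OO} prove plane-symmetric shock formation for relativistic fluids. Oliynyk \cite{O15} justified the cosmological Newtonian limit for suitably scaled families of data. In Theorem \ref{t:1} the scaling is produced by the evolution itself.

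Several tools are borrowed. The gauge is of the conformal wave type used in \cite{O16}. Spatial means are controlled separately, with the help of the gauge condition, as in \cite{BFW}. The improved regularity of the material derivative of the density was exploited by Had\v zi\'c and Speck \cite{HS}, and its improved decay in \cite{BFW}. Deducing instability from a sharp upper bound and one growing mode follows Guo and Strauss \cite{GS}. The comparison of irrotational dust with spherical collapse is due to Bertschinger and Jain \cite{BJ}; see also \cite{CT}. The use of the finite sound speed to force a breakdown is in the spirit of Sideris \cite{Sideris}.

\subsection{Overviews, ideas and outlines}

\underline{Difficulty 1: The vanishing sound speed.} Since $c_s\to0$, the density is uniformly controlled only with one derivative fewer than the velocity. The wave equations for the metric cannot afford this loss. In \S\ref{s:metric} we subtract from each derivative of the metric a potential, which solves an elliptic equation adapted to the fluid flow. The remainder solves a wave equation whose source is one derivative smoother and smaller by a factor $\eta^{-2}$. Gravitational radiation thereby decouples from the fluid, even at large contrast.

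\underline{Difficulty 2: The exact growth rate.} The linear stage lasts for a time that diverges as $\epsilon\to0$, so no loss in the rate is allowed. After the decoupling the fluid obeys a perturbed Euler--Poisson system. In \S\ref{s:fluid} we give an energy for it that grows exactly like $\eta^{2\lambda}$ if $\omega>0$, and is damped if $\omega<0$.

\underline{Difficulty 3: Passing beyond order one.} The estimates are tame, so we can follow the Newtonian solution for its whole life. We must then exclude that this solution breaks down while its density is bounded. This is done in Appendix \ref{s:dust}.

\underline{Difficulty 4: An actual singularity.} For $n<3$, sound travels only a finite comoving distance in infinite time. A spherical underdense core therefore stays an open FLRW solution, while its surroundings stay flat FLRW. The core expands faster and would have to overtake its surroundings.

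The reduced equations are derived in \S\ref{s:red}. They are estimated in \S\ref{s:metric} and \S\ref{s:fluid}, and the theorems are proved in \S\ref{s:proofs}.

\subsection{Notations}
Greek indices run from $0$ to $3$ and Latin indices from $1$ to $3$, with $x^0=\eta$. Indices of $u$ are lowered with $g$. We write $\nabla$ for the spatial gradient, $\partial=(\partial_\eta,\nabla)$, and $\partial^\alpha$ for spatial derivatives. The mean over $\Tb^3$ is $\av f$, and $\Delta^{-1}f$ is the mean-zero solution of $\Delta\phi=f-\av f$. We set
\[
s=\log\eta,\qquad D=\partial_\eta+v\cdot\nabla,\qquad \cD=\eta D=\partial_s+w\cdot\nabla,\qquad \vartheta=-\dv w,\qquad \gamma^{ij}=\av{g^{ij}} ,
\]
and $\gamma_{ij}$ is the inverse of $\gamma^{ij}$. The symbol $O_l(X)$ denotes a function whose $H^l$ norm is $\lesssim X$. The standard Moser product, composition and commutator estimates \cite[Ch.~13]{Taylor} are used freely.

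\section{The reduced equations}\label{s:red}

\subsection{The Einstein equations}\label{s:gauge}
Let $\Gamma$ be the Christoffel symbols of $g$. We impose
\begin{equation}\label{gauge}
X^\mu:=g^{\alpha\beta}\Gamma^\mu_{\alpha\beta}=2\cH h^{0\mu},\qquad h^{0\mu}|_{\eta=\eta_0}=0 .
\end{equation}
This is the wave gauge with prescribed source $\tilde g^{\alpha\beta}\tilde\Gamma^\mu_{\alpha\beta}=2\cH a^{-2}\delta^\mu_0$. With $\psi=\log a$, and with $\nabla^\mu$ denoting the connection of $g$ in this paragraph only,
\begin{align*}
\tilde R_{\mu\nu}&=R_{\mu\nu}-2\nabla_\mu\nabla_\nu\psi+2\nabla_\mu\psi\nabla_\nu\psi-(\Box\psi+2\nabla^\alpha\psi\nabla_\alpha\psi)g_{\mu\nu},\\
R^{\mu\nu}&=\tfrac12g^{\alpha\beta}\partial_\alpha\partial_\beta g^{\mu\nu}+\nabla^{(\mu}X^{\nu)}+Q^{\mu\nu},
\end{align*}
where $Q$ is quadratic in $\partial h$ with coefficients smooth in $h$. By \eqref{gauge}, $X^\mu-2\nabla^\mu\psi=2\cH\delta^\mu_0$ and $\Box\psi+2\nabla^\alpha\psi\nabla_\alpha\psi=\cH'g^{00}-2\cH^2$. The Einstein equations therefore become
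\begin{multline}\label{red}
\tfrac12g^{\alpha\beta}\partial_\alpha\partial_\beta h^{\mu\nu}-\cH\partial_\eta h^{\mu\nu}+Q^{\mu\nu}=a^2\bigl[(\rho+p)u^\mu u^\nu+\tfrac12(\rho-p)g^{\mu\nu}\bigr]\\
-2\cH'g^{0(\mu}\delta_0^{\nu)}-2\cH^2g^{0\mu}g^{0\nu}+(\cH'g^{00}-2\cH^2)g^{\mu\nu}.
\end{multline}
Let $S^{\mu\nu}$ be the right side of \eqref{red} multiplied by $2\eta^2/g^{00}$. With $b^i=-g^{0i}/g^{00}$ and $A^{ij}=-g^{ij}/g^{00}$, we obtain
\begin{equation}\label{wave}
\begin{gathered}
Ph:=\partial_\eta^2h-2b^i\partial_i\partial_\eta h-A^{ij}\partial_i\partial_jh+\frac4\eta\partial_\eta h=\eta^{-2}S+Q_1,\\
Q_1=-\frac{2Q}{g^{00}}+\Bigl(\frac4\eta+\frac{2\cH}{g^{00}}\Bigr)\partial_\eta h .
\end{gathered}
\end{equation}
By \eqref{eos} and \eqref{bg}, $S$ is a smooth function of $(s,h,v,q)$, and all its derivatives are bounded uniformly for large $s$. By the Friedmann equations, it vanishes whenever $h^{0\mu}=v=q=0$, for any value of $h^{ij}$.

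\subsection{The Euler equations}
Put $\Pi=g+u\otimes u$, $\beta_i=u^0u_i$ and $\mathsf G_{ij}=(u^0)^2\Pi_{ij}$. The acceleration one-forms of $\tilde u$ and $u$ differ by $\Pi_\nu^\mu\partial_\mu\psi$. The spatial components of the Euler equation and the conservation law $\partial_\mu(|g|^{1/2}e^qu^\mu)=0$ thus read
\begin{equation}\label{euler}
\begin{aligned}
\mathsf G_{ij}Dv^j+c_s^2\beta_iDq+c_s^2\partial_iq&=-(1-3c_s^2)\cH\beta_i-\Pi_{i\nu}\Gamma^\nu_{\alpha\beta}u^\alpha u^\beta,\\
Dq+\beta_iDv^i+\dv v&=-\tfrac12\Pi^{\mu\nu}Dg_{\mu\nu}.
\end{aligned}
\end{equation}
This system is symmetric hyperbolic once the second equation is multiplied by $c_s^2$.

We use the standard local theory for \eqref{red} and \eqref{euler} \cite{CB,Taylor}. Each datum near $\bar d$ has a unique smooth solution, which satisfies \eqref{gauge} and \eqref{EE}. The solution continues as long as $\|h\|_{H^{k+1}}+\|(\partial_\eta h,q,v)\|_{H^k}$ is bounded, $h$ and $v$ are pointwise small, and $c_s$ stays below $1$. On any fixed compact time interval this norm is $O(\epsilon)$.

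\subsection{Norms and basic bounds}
Define
\begin{gather*}
\cF=\|w\|_{H^k}+\|q\|_{H^{k-1}}+\bar\kappa\|q\|_{H^k},\qquad \cN=\cF+\eta^2\|\partial h\|_{H^k}+\eta|\av{h^{0\mu}}|,\\
\Lambda=\|q\|_{L^\infty}+\|w\|_{W^{1,\infty}}+\bar\kappa\|\nabla q\|_{L^\infty}.
\end{gather*}
Until the end of \S\ref{s:fluid} we consider a solution on an interval starting at $\eta_1$, on which
\begin{equation}\label{H}
\cN\le B,\qquad \|h\|_{L^\infty}\le h_0,\qquad \eta_1\ge\eta_*(B).
\end{equation}
Here $B\ge1$ is arbitrary, $h_0$ is a small fixed constant, and $\eta_*(B)$ is large. Constants written $C_B$, or implicit in $\lesssim$ and $O(\cdot)$, may depend on $B$. Constants written $C_\Lambda$ depend on an upper bound for $\Lambda$ but \emph{not} on $B$. None depends on the interval.

The Poincar\'e inequality gives
\begin{equation}\label{size}
h-\av h=O_{k+1}(\cN\eta^{-2}),\qquad h^{0\mu},\,v,\,\beta=O_k(\cN\eta^{-1}),\qquad c_s^2=O_k(\eta^{-2}).
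\end{equation}
Inserting \eqref{bg} and \eqref{size} in \eqref{red}, we find $Q_1=O_k(\cN\eta^{-4})$ and
\begin{equation}\label{S}
\begin{gathered}
S=-12\varrho\;\mathrm{diag}(1,\gamma^{ij})+O_{k-1}(\cN\eta^{-1}),\\
|S^{ij}+12\varrho\gamma^{ij}|\lesssim|\av{h^{00}}|+\cN\eta^{-2}.
\end{gathered}
\end{equation}
The second bound holds because $v$ and $h^{0i}$ enter $S^{ij}$ only quadratically.

\begin{lemma}\label{l:dt}
We have
\[
Dq=O_{k-1}(\cN\eta^{-1}),\qquad Dv,\ \partial_\eta^2h=O_{k-1}(\cN\eta^{-2}),\qquad \partial_\eta Dq,\ \partial_\eta Dv=O_{k-2}(\cN\eta^{-2}).
\]
\end{lemma}
\begin{proof}
The bound on $\partial_\eta^2h$ follows from \eqref{wave}. Solving \eqref{euler} expresses $Dq$ and $Dv$ as linear combinations of
\[
\dv v,\qquad \bar c_s^2\nabla q,\qquad \cH\beta,\qquad \partial h,
\]
with coefficients smooth in $(\bar z,h,v,q)$. The first term is $O_{k-1}(\cN\eta^{-1})$, and in $Dv$ it carries the factor $c_s^2\beta$. The other three are $O_{k-1}(\cN\eta^{-2})$. This proves the first two bounds. They imply
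\[
\partial_\eta v=O_{k-1}(\cN\eta^{-2}),\qquad \partial_\eta q=O_{k-2}(\cN\eta^{-1}),\qquad \bar\kappa\,\partial_\eta q=O_{k-1}(\cN\eta^{-1}).
\]
Hence the $\eta$-derivative of each of the four terms is $O_{k-2}(\cN\eta^{-2})$, and that of each coefficient is $O_{k-2}(\eta^{-1})$. The last bound follows.
\end{proof}

Finally we rescale \eqref{euler}. Put $\kappa=\eta c_s$ and $\mathsf b=\beta/\eta$. We use $\eta^2Dv=\cD w-w$ together with
\[
\beta_i=\gamma_{ij}(v^j+h^{0j})+O_k(\cN\eta^{-2}),\qquad \Pi_{i\nu}\Gamma^\nu_{\alpha\beta}u^\alpha u^\beta=\gamma_{ij}\partial_\eta h^{0j}+\tfrac12\partial_ih^{00}+O_k(\cN\eta^{-3}).
\]
The result is
\begin{gather}
\mathsf G\cD w+\kappa^2\mathsf b\,\cD q+\kappa^2\nabla q=F,\qquad \cD q+\mathsf b\cdot\cD w+\dv w=O_k(\cN\eta^{-1}),\label{fl}\\
F_i=-\gamma_{ij}w^j-\tfrac12\eta^2\partial_ih^{00}-\gamma_{ij}(\partial_s+1)(\eta h^{0j})+O_k(\cN\eta^{-1}).\label{F}
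\end{gather}

\section{Estimates for the metric}\label{s:metric}

\subsection{The spatial means}
Let $Z=|\av{h^{0\mu}}|+|\av{\partial_sh}|$, so that $\eta Z\lesssim\cN$.

\begin{lemma}\label{l:mean}
We have $|\av\varrho|\lesssim Z+\cN\eta^{-2}$ and
\[
\eta Z(\eta)\lesssim\Bigl(\frac{\eta_1}\eta\Bigr)^{\frac32}\Bigl(\eta_1Z(\eta_1)+\frac{\cN(\eta_1)}{\eta_1}\Bigr)+\frac{\cN(\eta)}\eta+\int_{\eta_1}^\eta\Bigl(\frac{\eta'}\eta\Bigr)^{\frac32}\frac{\cN(\eta')}{\eta'^2}\,d\eta' .
\]
\end{lemma}
\begin{proof}
Write $\cO$ for any quantity bounded by $C_B\cN\eta^{-2}$. By \eqref{size}, this includes $h-\av h$ and every product of two of $h^{0\mu},v,\partial_sh$. Put $\mathsf x=\av{h^{00}}$ and $J=(\det\gamma^{ij})^{-1/2}$. Then $|g|^{1/2}=J(1+\mathsf x/2)+\cO$ and $u^0=1-\mathsf x/2+\cO$. The quantity $M_0=\av{|g|^{1/2}e^qu^0}$ is conserved, so
\[
\mathsf y:=M_0/J-1=\av\varrho+\cO,\qquad \partial_s\mathsf y=-(1+\mathsf y)\,\partial_s\log J .
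\]

Let $\mathsf R$ be the scalar curvature of a slice in the metric $g$. Let $\mathsf E$ be its second fundamental form multiplied by the lapse. The Hamiltonian constraint is
\[
\mathsf R-g^{00}\bigl(6\cH^2+4\cH\tr\mathsf E+(\tr\mathsf E)^2-|\mathsf E|^2\bigr)=2a^2\rho+2a^2(\rho+p)\Bigl(\frac{(u^0)^2}{|g^{00}|}-1\Bigr).
\]
Here $\mathsf E=\cO$, and the last bracket is quadratic in $v$ and $h^{0i}$. Up to terms quadratic in $\nabla h$, the curvature $\mathsf R$ is a divergence, so $\eta^2\av{\mathsf R}=\cO$. The divergence of the shift drops out of the mean of $\tr\mathsf E$, so $\eta\av{\tr\mathsf E}=\partial_s\log J+\cO$. Also $\rho/\bar\rho=1+\varrho+\cO$. Dividing by $6\cH^2=2a^2\bar\rho$ and averaging gives
\[
\partial_s\log J=3(\mathsf x+\mathsf y)+\cO .
\]
This proves the bound on $\av\varrho$, and shows that $\mathsf y=O(\cN\eta^{-1})$.

Next, multiply \eqref{gauge} by $\eta$ and average, using $X^\mu=-\partial_\alpha h^{\alpha\mu}-g^{\alpha\mu}\partial_\alpha\log|g|^{1/2}$. This yields
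\[
-\tfrac12\partial_s\mathsf x+\partial_s\log J=4\mathsf x+\cO,\qquad -\partial_s\av{h^{0i}}=4\av{h^{0i}}+\cO .
\]
Lastly, multiply the $ij$ component of \eqref{wave} by $\eta^2$ and average. Integrate the spatial derivatives by parts and use \eqref{S}. Altogether,
\begin{gather*}
\partial_s\mathsf x=-2\mathsf x+6\mathsf y+\cO,\qquad \partial_s\mathsf y=-3\mathsf x-3\mathsf y+\cO,\qquad \partial_s\av{h^{0i}}=-4\av{h^{0i}}+\cO,\\
\partial_s^2\gamma^{ij}+3\partial_s\gamma^{ij}=O(|\mathsf x|+|\mathsf y|)+\cO .
\end{gather*}
The eigenvalues of the $(\mathsf x,\mathsf y)$ system have real part $-5/2$. So $Y=(\mathsf x,\mathsf y,\av{h^{0i}},\partial_s\gamma^{ij})$ satisfies
\[
|Y(s)|\lesssim e^{-\frac52(s-s_1)}|Y(s_1)|+\int_{s_1}^se^{-\frac52(s-s')}e^{-2s'}\cN\,ds' ,\qquad s_1=\log\eta_1.
\]
Since $|Y|\lesssim Z+\cO$ and $Z\lesssim|Y|+\cO$, the lemma follows.
\end{proof}

\subsection{Removing the potentials}
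Define
\[
\tilde A^{ij}=A^{ij}-v^iv^j-b^iv^j-v^ib^j,\qquad \cL=-\partial_i\tilde A^{ij}\partial_j .
\]
For $1\le|\alpha|\le k$, let $\phi_\alpha$ be the mean-zero solution of
\[
\cL\phi_\alpha=f_\alpha:=\eta^{-2}\partial^\alpha S,\qquad\text{and put}\qquad r_\alpha=\partial^\alpha h-\phi_\alpha .
\]

\begin{lemma}\label{l:pot}
We have
\[
\phi_\alpha=O_1(\cN\eta^{-2}),\qquad \partial_\eta\phi_\alpha=O_0(\cN\eta^{-3}),\qquad Pr_\alpha=O_0(\cN\eta^{-4}).
\]
\end{lemma}
\begin{proof}
We omit the index $\alpha$ on $\phi$ and $f$.

\emph{The source.} Let $S_1=\eta^{-2}S$. The chain rule and Lemma \ref{l:dt} give
\begin{gather*}
S_1=O_{k-1}(\cN\eta^{-2}),\qquad \partial_\eta S_1=O_{k-2}(\cN\eta^{-3}),\\
DS_1=O_{k-1}(\cN\eta^{-3}),\qquad \partial_\eta DS_1=O_{k-2}(\cN\eta^{-4}).
\end{gather*}
We have $Df=\partial^\alpha DS_1-[\partial^\alpha,v\cdot\nabla]S_1$. The commutator is a sum of terms $\partial^{\alpha'}v\cdot\nabla\partial^{\alpha-\alpha'}S_1$ with $l=|\alpha'|\ge1$. These lie in $H^{k-l}\cdot H^{l-2}\subset H^{-1}$. Their $\eta$-derivatives lie in $H^{k-1-l}\cdot H^{l-2}+H^{k-l}\cdot H^{l-3}\subset H^{-2}$. Since $v=O_k(\eta^{-1})$ and $\partial_\eta v=O_{k-1}(\eta^{-2})$, we obtain
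\begin{equation}\label{f}
f=O_{-1}(\cN\eta^{-2}),\qquad Df=O_{-1}(\cN\eta^{-3}),\qquad \partial_\eta Df=O_{-2}(\cN\eta^{-4}).
\end{equation}

\emph{The elliptic estimates.} By Lemma \ref{l:dt}, $\partial\tilde A=O_{k-1}(\eta^{-2})$ and $\partial_\eta^2\tilde A=O_{k-2}(\eta^{-2})$. The operator $\cL$ is uniformly elliptic, so
\[
\|\chi\|_{H^l}\lesssim\|\cL\chi\|_{H^{l-2}}+|\av\chi|\qquad(l=0,1).
\]
The case $l=0$ follows from $H^2$ regularity by duality. The commutator $\mathcal C=[\cL,D]$ is a spatial operator of second order. Its coefficients are $O(\eta^{-1})$ in $C^2$, and their $\eta$-derivatives are $O(\eta^{-2})$ in $C^2$. We have $\av{D\phi}=-\av{\phi\dv v}$ and
\[
\cL D\phi=Df+\mathcal C\phi,\qquad \cL\,\partial_\eta D\phi=\partial_\eta Df+(\partial_\eta\mathcal C)\phi+\mathcal C\partial_\eta\phi-(\partial_\eta\cL)D\phi .
\]
Using \eqref{f} and $\partial_\eta\phi=D\phi-v\cdot\nabla\phi$, we get in turn
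\[
\phi=O_1(\cN\eta^{-2}),\quad D\phi=O_1(\cN\eta^{-3}),\quad \partial_\eta\phi=O_0(\cN\eta^{-3}),\quad \partial_\eta D\phi=O_0(\cN\eta^{-4}).
\]

\emph{The wave operator.} Substituting $\partial_\eta=D-v\cdot\nabla$ gives the identity
\[
P\phi=\cL\phi+\partial_\eta D\phi-(v+2b)^i\partial_iD\phi+\bigl[\partial_i\tilde A^{ij}+(v+2b)^i\partial_iv^j-\partial_\eta v^j\bigr]\partial_j\phi+\frac4\eta\partial_\eta\phi .
\]
The coefficient $\tilde A$ was chosen so that no other second spatial derivative of $\phi$ appears. Hence $P\phi=f+O_0(\cN\eta^{-4})$. On the other hand, $\nabla A$, $\nabla b=O_k(\eta^{-2})$, so $[P,\partial^\alpha]h=O_0(\cN\eta^{-4})$. By \eqref{wave}, $P\partial^\alpha h=f+O_0(\cN\eta^{-4})$ as well. Subtracting completes the proof.
\end{proof}

\subsection{Decoupling}
The part of the metric that is not Newtonian is measured by
\[
\cW=\eta^2\sum_{1\le|\alpha|\le k}\|\partial r_\alpha\|_{L^2}+\eta Z+\frac\cN\eta,\qquad\text{and we put}\qquad \cR=\cW+\|h\|_{L^\infty}\cN .
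\]

\begin{proposition}\label{p:metric}
Under \eqref{H},
\begin{gather}
\cW\lesssim\cN\le C_\Lambda\cF+C_B\cW,\qquad |\av\varrho|\lesssim\cW/\eta,\label{equiv}\\
\cW(\eta)+\|h(\eta)\|_{L^\infty}\lesssim\cW(\eta_1)+\|h(\eta_1)\|_{L^\infty}+\frac{\cN(\eta)}\eta+\int_{\eta_1}^\eta\frac{\cN}{\eta'^2}\,d\eta',\label{W}\\
F=-w-6\nabla\Delta^{-1}\varrho+O_k(\cR).\label{force}
\end{gather}
\end{proposition}
\begin{proof}
Let $\Delta_\gamma=\gamma^{ij}\partial_i\partial_j$. Since $\|\tilde A-\gamma\|_{L^\infty}\lesssim\eta^{-1}$, \eqref{S} gives
\[
\eta^2\phi_\alpha=12\,\mathrm{diag}(1,\gamma^{ij})\,\partial^\alpha\Delta_\gamma^{-1}\varrho+O_1(\cN\eta^{-1}).
\]
With Lemma \ref{l:pot} and the Poincar\'e inequality, it follows that
\[
\eta^2\nabla h=12\,\mathrm{diag}(1,\gamma^{ij})\nabla\Delta_\gamma^{-1}\varrho+O_k(\cW),\qquad \eta^2\partial_\eta h,\ \eta h^{0\mu}=O_k(\cW).
\]
As $\|\varrho\|_{H^{k-1}}\le C_\Lambda\cF$, this and Lemma \ref{l:mean} prove \eqref{equiv}. Inserting these formulas in \eqref{F} proves \eqref{force}.

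For \eqref{W}, put $\tilde r=\eta^2r_\alpha$, which has mean zero. Then
\[
\partial_\eta^2\tilde r-2b^i\partial_i\partial_\eta\tilde r-A^{ij}\partial_i\partial_j\tilde r=\eta^2Pr_\alpha-\frac4\eta\,b\cdot\nabla\tilde r+\frac2{\eta^2}\tilde r=O_0(\cN\eta^{-2}).
\]
The energy $\mathsf e^2=\int(|\partial_\eta\tilde r|^2+A^{ij}\partial_i\tilde r\,\partial_j\tilde r)$ is equivalent to $\eta^4\|\partial r_\alpha\|_{L^2}^2$. Since $|\partial A|+|\partial b|\lesssim\eta^{-2}$ and $\mathsf e\lesssim\cN$, the multiplier $\partial_\eta\tilde r$ gives $\partial_\eta\mathsf e\lesssim\cN\eta^{-2}$. Integrate this, and add Lemma \ref{l:mean} and the integral of $|\partial_\eta h|\lesssim\cN\eta^{-2}$.
\end{proof}

\section{Estimates for the fluid}\label{s:fluid}

By \eqref{size} and Lemma \ref{l:dt}, the coefficients in \eqref{fl} satisfy
\begin{equation}\label{coef}
\begin{gathered}
\mathsf G-I=O_k(\|h\|_{L^\infty}+\eta^{-1}),\qquad \nabla\mathsf G,\ \partial_s\mathsf G=O_{k-1}(\eta^{-1}),\\
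\mathsf b,\ \kappa^2\mathsf b=O_k(\eta^{-2}),\qquad \partial_s\mathsf b=O_{k-1}(\eta^{-2}).
\end{gathered}
\end{equation}
Moreover $\kappa^2=\bar\kappa^2e^{q/n}(1-\bar z)/(1-\bar ze^{q/n})$, and $\cD w,\cD q=O_{k-1}(\cN)$. So, one derivative below the top order, \eqref{fl} and \eqref{force} give the Euler--Poisson system
\begin{equation}\label{EP}
\cD q+\dv w=O_{k-1}(\cR),\qquad \cD w+w+\kappa^2\nabla q+6\nabla\Delta^{-1}\varrho=O_{k-1}(\cR).
\end{equation}

\begin{proposition}\label{p:fluid}
Assume \eqref{H} and $\omega\ne0$. If $n=3$, assume also that $\Lambda$ is small. There is an energy $E\ge0$ such that $E\le C_\Lambda\cF^2$, $\cF\le C_\Lambda E^{1/2}+C_B\cW$, and
\begin{equation}\label{E}
\tfrac12\partial_sE\le\lambda E+(C_\Lambda\Lambda\cF+C_B\cR)\cF .
\end{equation}
If $\omega>0$, then $\lambda$ is the number defined in \S\ref{s:ref}. If $\omega<0$, then $\lambda$ stands for a negative constant.
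\end{proposition}
\begin{proof}
Write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $H^{k-1}$, and $\mathring q=q-\av q$. Let $\mathcal E$ denote any term bounded by $(C_\Lambda\Lambda\cF+C_B\cR)\cF$. Set
\[
E_1=\sum_{|\alpha|\le k-1}\sum_{l=1}^3\int\Bigl(\mathsf G_{ij}w_{\alpha l}^iw_{\alpha l}^j+2\kappa^2q_{\alpha l}\,\mathsf b\cdot w_{\alpha l}+\kappa^2q_{\alpha l}^2\Bigr),\qquad (w_{\alpha l},q_{\alpha l})=\partial_l\partial^\alpha(w,q).
\]
Then $E_1=\|\nabla w\|^2+\bar\kappa^2\|\nabla q\|^2+\mathcal E$.

\emph{Step 1: Energy identities.} Apply $\partial_l\partial^\alpha$ to \eqref{fl}. Multiply the first equation by $w_{\alpha l}$ and the second by $\kappa^2q_{\alpha l}$, and integrate. The commutator estimate gives
\[
\|[\partial_l\partial^\alpha,w\cdot\nabla]w\|_{L^2}+\bar\kappa\|[\partial_l\partial^\alpha,w\cdot\nabla]q\|_{L^2}+\|[\partial_l\partial^\alpha,\kappa^2]\nabla q\|_{L^2}\le C_\Lambda\Lambda\cF .
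\]
By \eqref{coef}, the commutators with $\mathsf G$, $\mathsf b$ and $\kappa^2\mathsf b$ are $O_0(\cN\eta^{-1})$. The two pressure terms combine to $-\int q_{\alpha l}\,w_{\alpha l}\cdot\nabla\kappa^2=\mathcal E$. The only derivative of a coefficient that does not contribute to $\mathcal E$ alone is
\[
\cD\log\kappa^2=2-\tfrac6n+\tfrac1n\cD q+O(\eta^{-2}),\qquad\text{where}\quad |\cD q|\le C\Lambda+C_B\cR .
\]
Since $\|\varrho-q\|\le C_\Lambda\Lambda\cF$, the gravitational term is $-6(\nabla w,\nabla\nabla\Delta^{-1}\varrho)=6(\mathring q,\vartheta)+\mathcal E$. Therefore
\[
\tfrac12\partial_sE_1=-\|\nabla w\|^2+\bigl(1-\tfrac3n\bigr)\bar\kappa^2\|\nabla q\|^2+6(\mathring q,\vartheta)+\mathcal E .
\]
For $|\alpha|\le k-1$ we have $\|[\partial^\alpha,w\cdot\nabla]q\|_{L^2}\le C(\|\nabla w\|_{L^\infty}\|q\|+\|q\|_{L^\infty}\|\nabla w\|)$. So \eqref{EP} gives
\[
\tfrac12\partial_s\|\mathring q\|^2=(\mathring q,\vartheta)+\mathcal E,\qquad \tfrac12\partial_s|\av w|^2=-|\av w|^2+\mathcal E .
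\]
If $n=3$, then $\cF$ controls $\|q\|_{H^k}$. Writing $(\mathring q,\vartheta)=(\nabla q,w)$, we also obtain from \eqref{EP}
\[
\partial_s(\mathring q,\vartheta)=\|\vartheta\|^2-(\mathring q,\vartheta)+6\|\mathring q\|^2-\kappa_*^2\|\nabla q\|^2+\mathcal E .
\]

\emph{Step 2: The case $\omega>0$.} Let $E=E_1+(2\omega-6)\|\mathring q\|^2+|\av w|^2$. By \eqref{omega} and the Poincar\'e inequality,
\begin{equation}\label{poin}
\kappa_*^2\|\nabla q\|^2\ge(6-\omega)\|\mathring q\|^2 .
\end{equation}
Hence $E$ is equivalent to $\|w\|_{H^k}^2+\|\mathring q\|^2+\bar\kappa^2\|\nabla q\|^2$. For $n<3$ this needs no smallness of $\Lambda$, since $2\omega-6=6$. Using $n\le3$, $\|\vartheta\|\le\|\nabla w\|$ and $\omega=\lambda(1+\lambda)$, we get
\[
\tfrac12\partial_sE\le-\|\nabla w\|^2+2\omega(\mathring q,\vartheta)+\mathcal E\le\lambda\bigl(\|\nabla w\|^2+\omega\|\mathring q\|^2\bigr)+\mathcal E\le\lambda E+\mathcal E .
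\]
The last step uses \eqref{poin}.

\emph{Step 3: The case $\omega<0$.} Now $n=3$, and \eqref{poin} gives $\kappa_*^2\|\nabla q\|^2-6\|\mathring q\|^2\ge c\|\nabla q\|^2$. For a small $\mu>0$, let $E=E_1-6\|\mathring q\|^2+2\mu(\mathring q,\vartheta)+|\av w|^2$. It is equivalent to the same norm as in Step 2, and
\[
\tfrac12\partial_sE\le-\|\nabla w\|^2-|\av w|^2+\mu\bigl(\|\vartheta\|^2-(\mathring q,\vartheta)-c\|\nabla q\|^2\bigr)+\mathcal E\le-c'E+\mathcal E .
\]

In both cases $|\av q|\le|\log(1+\av\varrho)|+\|\mathring q\|_{L^\infty}$. With \eqref{equiv}, this gives the bound on $\cF$.
\end{proof}

\section{Proofs of the Main Theorems}\label{s:proofs}

\subsection{The linear stage}

\begin{proposition}\label{p:lin}
Let $\omega>0$. There are $C,\delta,\nu>0$ such that, for small $\epsilon$, the solution exists as long as $\epsilon\eta^\lambda\le\delta$. It satisfies
\[
\cN\le C\epsilon\eta^\lambda,\qquad \cW+\|h\|_{L^\infty}\le C\epsilon\eta^{\lambda-\nu},
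\]
where $\cW$ is considered only for $\eta$ beyond a fixed large time $\eta_1$.
\end{proposition}
\begin{proof}
Take $B=1$ and $\nu=\frac12\min\{\lambda,1\}$. Let $\eta_1$ be large. By the local theory, $\cN(\eta_1)+\|h(\eta_1)\|_{L^\infty}\le\epsilon_1:=C(\eta_1)\epsilon$. Put $\mathsf a=\epsilon_1(\eta/\eta_1)^\lambda$. Consider an interval starting at $\eta_1$ on which $\mathsf a\le\delta_1$, $\cN$ is small and \eqref{H} holds. Let $\Theta$ be the supremum of $\cN/\mathsf a$ on it. By \eqref{W},
\begin{equation}\label{Wa}
\cW+\|h\|_{L^\infty}\le C(1+\Theta/\eta_1)\,\mathsf a\,(\eta_1/\eta)^\nu .
\end{equation}
Since $\Lambda\le C\cF$, \eqref{E} gives
\[
\partial_s(E/\mathsf a^2)\le C\Theta^3\mathsf a+C\Theta(1+\Theta/\eta_1)(\eta_1/\eta)^\nu .
\]
Integrate this and use $\cN\le C(E^{1/2}+\cW)$. We obtain
\[
\Theta^2\le C\bigl(1+\Theta+\Theta^2/\eta_1+\delta_1\Theta^3\bigr),
\]
with $C$ independent of $\eta_1$ and $\delta_1$. Fix $\eta_1$ large, and then $\delta_1$ small. Initially $\Theta\le1$, so by continuity $\Theta$ stays below a fixed constant. Together with \eqref{Wa}, this improves the assumptions on $\cN$ and $h$. Hence the solution continues until $\mathsf a=\delta_1$.
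\end{proof}

This proves Theorem \ref{t:1}(1). We decrease $\nu$ so that also $|\bar\kappa^2-\kappa_*^2|\le C\eta^{-\nu}$.

\begin{lemma}\label{l:mode}
Let $\omega>0$. The operator $\cT:\cX\to H^{k-1}$ is bounded. Suppose $\epsilon_j=\|d_j-\bar d\|_\cX\to0$ and $(d_j-\bar d)/\epsilon_j\rightharpoonup\dot d$, and put $e^{\lambda\tau}=\epsilon_j\eta^\lambda$. Then for each $\xi\ne0$ and each $\tau$ with $e^{\lambda\tau}\le\delta$,
\[
\limsup_{j\to\infty}\Bigl|(\hat q_j,\hat\vartheta_j)(\tau,\xi)-e^{\lambda\tau}(1,\lambda)\,\widehat{\cT\dot d}(\xi)\Bigr|\le C_\xi e^{2\lambda\tau}.
\]
\end{lemma}
\begin{proof}
Let $Y_j=\epsilon_j^{-1}\eta^{-\lambda}(\hat q_j,\hat\vartheta_j)(\xi)$, which is bounded. By \eqref{EP} and Proposition \ref{p:lin},
\[
\partial_sY_j=(\mathsf A_\xi-\lambda)Y_j+O(\epsilon_j\eta^\lambda+\eta^{-\nu}),\qquad \mathsf A_\xi=\begin{pmatrix}0&1\\6-\kappa_*^2|\xi|^2&-1\end{pmatrix}.
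\]
As $s\to\infty$, the matrix $e^{s(\mathsf A_\xi-\lambda)}$ converges. Its limit is a projection onto the line spanned by $(1,\lambda)$ if $\lambda$ is an eigenvalue of $\mathsf A_\xi$, and is zero otherwise. For $s'\le s$,
\begin{equation}\label{duh}
Y_j(s)=e^{(s-s')(\mathsf A_\xi-\lambda)}Y_j(s')+O(\epsilon_je^{\lambda s}+e^{-\nu s'}).
\end{equation}

On compact time intervals, $\epsilon_j^{-1}(h_j,q_j,v_j)$ is bounded. By compactness and uniqueness, it converges in lower norms to the linearized solution with datum $\dot d$. That solution inherits the bounds of Proposition \ref{p:lin} with $\epsilon$ replaced by $1$. The limit $\dot Y$ of $Y_j$ satisfies \eqref{duh} without the term $\epsilon_je^{\lambda s}$. So $\dot Y(s)$ converges as $s\to\infty$, to a multiple of $(1,\lambda)$. On nonzero modes $\varrho_{\rm com}-\dot q=O(\eta^{\lambda-2})$, so by \eqref{T} the limit is $(1,\lambda)\widehat{\cT\dot d}(\xi)$.

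The bound $\|\dot q\|_{H^{k-1}}\le C\eta^\lambda$ gives $\|\cT\dot d\|_{H^{k-1}}\le C$. Every unit vector of $\cX$ occurs as such a $\dot d$, so $\cT$ is bounded. Finally, evaluate \eqref{duh} at $s=\tau-\lambda^{-1}\log\epsilon_j$. Let first $j\to\infty$, and then $s'\to\infty$.
\end{proof}

In particular, $\cT$ is compact from $\cX$ to $C^0(\Tb^3)$.

\subsection{The proof of Theorem \ref{t:1}}
We prove (3), and then deduce (2).

\subsubsection*{Step 1: The limit at small contrast}
Let $e^{2\tau_1}=\delta$. On each compact subset of $(-\infty,\tau_1]$ we have $\eta\to\infty$ as $j\to\infty$. Hence $\bar\kappa\to0$ there, and Proposition \ref{p:lin} gives
\[
\cN_j\le Ce^{2\tau},\qquad \cW_j+\|h_j\|_{L^\infty}\to0 .
\]
By \eqref{EP}, $\partial_\tau(q_j,w_j)$ is bounded in $H^{k-2}\times H^{k-1}$. So every subsequence has a further subsequence that converges locally uniformly in this space. The limit solves \eqref{dust} and is $O(e^{2\tau})$ in $H^{k-1}\times H^k$. By the local theory for \eqref{dust}, it is continuous in that space. Lemma \ref{l:mode} and compactness of the Sobolev embedding give \eqref{grow} with $\varrho_1=\cT\dot d$. Thus the limit extends to a growing solution $(q,w)$ on $(-\infty,\tau_*)$. It is unique by Lemma \ref{l:dust}, so the whole sequence converges.

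\subsubsection*{Step 2: Continuation to large contrast}
Fix $\tau_2\in(\tau_1,\tau_*)$, and put
\[
\Lambda_0=1+\sup_{[\tau_1,\tau_2]}\bigl(\|q\|_{L^\infty}+\|w\|_{W^{1,\infty}}\bigr).
\]
Let $B$ be a large number, to be chosen. Let $I_j\subset[\tau_1,\tau_2]$ be the largest interval starting at $\tau_1$ on which the $j$th solution exists and
\[
\cN_j\le B,\qquad \Lambda_j\le\Lambda_0,\qquad \|h_j\|_{L^\infty}\le h_0 .
\]
For large $j$, \eqref{H} holds on $I_j$. We improve the three bounds.

First, \eqref{W} shows that $\cW_j+\|h_j\|_{L^\infty}\to0$ uniformly on $I_j$. Hence $\cR_j\to0$.

Second, \eqref{E} gives $\partial_\tau E_j\le C_{\Lambda_0}E_j+o(1)$. By Gronwall's inequality and \eqref{equiv}, $\cN_j\le B_0+o(1)$, where $B_0$ is independent of $B$. Choose $B=B_0+1$.

Third, $\|\kappa^2\nabla q_j\|_{H^{k-1}}\le C_B\bar\kappa\to0$. So by \eqref{EP}, $(q_j,w_j)$ solves \eqref{dust} up to errors that tend to zero in $H^{k-1}$. The difference $(q',w')=(q_j-q,w_j-w)$ satisfies
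\begin{align*}
(\partial_\tau+w_j\cdot\nabla)q'&=-w'\cdot\nabla q-\dv w'+o(1),\\
(\partial_\tau+w_j\cdot\nabla)w'&=-w'\cdot\nabla w-w'-6\nabla\Delta^{-1}(\varrho_j-\varrho)+o(1).
\end{align*}
The energy estimate in $L^2\times H^1$ shows that $(q',w')\to0$ uniformly on $I_j$. By interpolation, the convergence holds in $H^{k-2}\times H^{k-1}$. Hence $\Lambda_j\le\Lambda_0-\frac12$ for large $j$.

It follows that $I_j=[\tau_1,\tau_2]$ for large $j$. This proves (3).

\subsubsection*{Step 3: Large contrast}
Suppose that (2) fails for some $\theta$ and $\Omega$, along data $d_j$ with $\epsilon_j\to0$. Pass to a subsequence with $\dot d_j:=(d_j-\bar d)/\epsilon_j\rightharpoonup\dot d$. Then $\cT\dot d_j\to\varrho_1:=\cT\dot d$ uniformly, and $\|\varrho_1\|_{L^2}\ge\theta$. By Lemma \ref{l:dust}, there is $\tau_2<\tau_*$ at which the growing solution has $\max\varrho>\Omega$. Also $e^{2\tau_2}\max\varrho_1<\delta_c$. By (3), the conclusion of (2) holds for large $j$ with $\eta_\star^2=e^{2\tau_2}/\epsilon_j$. This is a contradiction. \qed

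\subsection{The proof of Theorem \ref{t:2}}

\subsubsection*{Step 1: The data}
Let $r=|x|$ and $r_0=L/12$. Since $n<3$, \eqref{bg} shows that $\bar c_s$ is integrable in $\eta$. Choose $\eta_1\ge\eta_0$ so large that, with $a_1=a(\eta_1)$,
\begin{equation}\label{choice}
\int_{\eta_1}^\infty\bar c_s\,d\eta<\frac{r_0}2,\qquad \frac{(4r_0)^3}3\sup_{\eta\ge\eta_1}\bar\rho a^3<a_1r_0 .
\end{equation}
Let $\chi(r)$ be smooth, equal to $1$ for $r\le2r_0$ and to $0$ for $r\ge3r_0$. On $\Sigma=\{\eta=\eta_1\}$ prescribe the metric
\[
a_1^2\Bigl(\frac{dr^2}{1+\varepsilon\chi(r)r^2}+r^2g_{\mathbb S^2}\Bigr),
\]
which is flat outside the ball $r<3r_0$. Let the second fundamental form be $\cH(\eta_1)/a_1$ times this metric, and let $\tilde u$ be the unit normal. The momentum constraint holds, and the Hamiltonian constraint defines $\rho=\bar\rho+O(\varepsilon)$. Solving backwards to $\eta_0$ gives data $d_\varepsilon=\bar d+O(\varepsilon)$ with the same maximal development. So it suffices to work to the future of $\Sigma$.

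For $r\ge3r_0$ the data are those of the flat FLRW solution. For $r\le2r_0$ they are those of an open FLRW solution. Its scale factor $a_\varepsilon$, as a function of proper time from $\Sigma$, satisfies
\[
(da_\varepsilon/dt)^2=\tfrac13\rho_\varepsilon a_\varepsilon^2+\varepsilon,\qquad\text{so that}\quad a_\varepsilon\ge a_1+\sqrt\varepsilon\,t .
\]

\subsubsection*{Step 2: Comoving coordinates}
The two-form $d(\mathfrak h\tilde u^\flat)$ is annihilated by $\tilde u$ and transported by the flow. Since $\tilde u^\flat$ pulls back to zero on $\Sigma$, it follows that $\mathfrak h\tilde u^\flat=-d\varphi$ for a function $\varphi$ that vanishes on $\Sigma$. Label each fluid line by its point $x\in\Sigma$. The future of $\Sigma$ in the maximal development is then a set $\{0\le\varphi<T(x)\}$, with $T>0$ lower semicontinuous. Put $T_*=\min T$.

Express both FLRW solutions in the coordinates $(\varphi,x)$. Let $r_+(\varphi)$ be the outgoing sound ray of the flat solution that starts at $3r_0$. Let $r_-(\varphi)$ be the ingoing sound ray of the open solution that starts at $2r_0$. The comoving sound horizon of the open solution is
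\[
\int_{a_1}^\infty\frac{c_s\,da}{a\,(\rho_\varepsilon a^2/3+\varepsilon)^{1/2}} .
\]
By dominated convergence, it tends to the integral in \eqref{choice} as $\varepsilon\to0$. So for small $\varepsilon$ and all $\varphi\ge0$,
\[
r_0<r_-<r_+<4r_0 .
\]

\subsubsection*{Step 3: The two FLRW regions persist}
We claim that for $\varphi<T_*$ the solution is rotationally invariant in $r<5r_0$, is the open FLRW solution in $r\le r_-$, and is the flat FLRW solution outside the ball $r<r_+$.

These properties are closed in $\varphi$. Suppose that they hold up to $\varphi_1<T_*$. The slice $\{\varphi=\varphi_1\}$ is compact and spacelike. By local geometric uniqueness \cite{CB}, two solutions that induce the same data on an open part of this slice are isometric near that part. The isometry respects the comoving coordinates, because these are built from the slice and the flow. Hence, given a small $\delta'>0$, there is a short time after $\varphi_1$ during which the solution is rotationally invariant in $r<5r_0$ and agrees with the two FLRW solutions in $r\le r_-(\varphi_1)-\delta'$ and $r\ge r_+(\varphi_1)+\delta'$.

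To treat the two remaining thin annuli, write
\[
\tilde g=-\mathfrak h^{-2}d\varphi^2+\ell^2dr^2+R^2g_{\mathbb S^2},\qquad e=\ell^{-1}\partial_r,\qquad U=\tilde uR,\qquad V=eR .
\]
Define $\mathfrak m$ by $V^2=1+U^2-2\mathfrak m/R$. The Misner--Sharp equations \cite{MS} state that $\sigma R^2\ell$ is independent of $\varphi$, that $e\mathfrak m=\frac12\rho R^2V$, and that, where $V\ne0$,
\begin{gather*}
\tilde uR=U,\qquad \tilde u\mathfrak m=-\tfrac12pR^2U,\\
\tilde uU+Vc_s^2\,e\log\sigma=-\frac{\mathfrak m}{R^2}-\frac12pR,\qquad \tilde u\log\sigma+\frac{eU}V=-\frac{2U}R .
\end{gather*}
Near $r_\pm(\varphi_1)$ we have $V>0$. There these four equations form a closed symmetrizable hyperbolic system for $(R,\mathfrak m,U,\log\sigma)$. Its characteristics are the fluid lines and the sound rays. The given function $\sigma R^2\ell$ of $r$ agrees with that of the relevant FLRW solution in $r\ge3r_0$ and in $r\le2r_0$. The difference from that FLRW solution therefore satisfies a homogeneous linear system whose principal part is the FLRW one. By the energy estimate, the difference vanishes in $r\ge r_+(\varphi)$ and in $r\le r_-(\varphi)$, respectively. This proves the claim.

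\subsubsection*{Step 4: The core overtakes the exterior}
Let $R_\pm$ be the values of $R$ at $r_\pm$. We show that $V>0$ on $[r_-,r_+]$ for all $\varphi<T_*$. This holds initially. At a first time of failure we would have $V\ge0$ on this interval, so $R$ and $\mathfrak m$ would be nondecreasing in $r$. Then \eqref{choice} would give
\[
\frac{2\mathfrak m}R\le\frac{\bar\rho a^3r_+^3}{3R_-}\le\frac{\bar\rho a^3(4r_0)^3}{3a_1r_0}<1 .
\]
Hence $V^2>0$ on the whole interval, a contradiction.

Consequently $R_-<R_+$ for $\varphi<T_*$. In both FLRW regions $d\varphi=\mathfrak h\,dt$ with $1\le\mathfrak h\le C$. Therefore
\[
C^{-1}r_0\sqrt\varepsilon\,\varphi\le R_-<R_+\le Cr_0(1+\varphi)^{2/3},
\]
which forces $T_*\le C\varepsilon^{-3/2}$.

\subsubsection*{Step 5: An incomplete geodesic}
Choose $x_*$ with $T(x_*)=T_*$, and let $P_j=(\varphi_j,x_*)$ with $\varphi_j\uparrow T_*$. These points run along a future inextendible timelike curve, so they leave every compact set. By global hyperbolicity, each $P_j$ is joined to $\Sigma$ by a maximizing timelike geodesic, which is normal to $\Sigma$. Since $\tilde g^{-1}(d\varphi,d\varphi)=-\mathfrak h^2\le-1$, its length is at most $\varphi_j<T_*$. Along a subsequence the foot points converge in $\Sigma$. If the normal geodesic from the limit point had length greater than $T_*$, a subsequence of $P_j$ would converge. So its length is at most $T_*$. Extending it backwards to $\{\eta=\eta_0\}$ adds a bounded length. \qed

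\subsection{The proof of Theorem \ref{t:3}}

\subsubsection*{Step 1: Instability}
Let $M>M_J$. Apply Lemma \ref{l:mode} to the six modes with $|\xi|=2\pi/L$, and use $\|\varrho-q\|_{L^2}\le Ce^{2\lambda\tau}$. For any sequence of data as in that lemma that satisfies \eqref{cone},
\[
\liminf_{j\to\infty}\|\varrho_j(\tau)\|_{L^2}\ge\theta e^{\lambda\tau}-Ce^{2\lambda\tau}.
\]
Take $e^{\lambda\tau}=c\theta$ with $c=\min\{\delta,1/(4C)\}$. The right side is then at least $3c\theta^2/4$. Part (2) follows by passing to weakly convergent subsequences, as in Step 3 of the proof of Theorem \ref{t:1}.

\subsubsection*{Step 2: Global existence}
Let $M<M_J$. Take $B=1$, and let $\eta_1$ and $\epsilon_1$ be as in the proof of Proposition \ref{p:lin}. Now let $\Theta=\sup\cN$ on an interval where $\cN$ is small and \eqref{H} holds. By \eqref{W},
\[
\cW+\|h\|_{L^\infty}\le C(\epsilon_1+\Theta/\eta_1).
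\]
Since $\lambda<0$ in \eqref{E}, we obtain
\[
\Theta^2\le C\bigl(\epsilon_1^2+\epsilon_1\Theta+\Theta^2/\eta_1+\Theta^3\bigr).
\]
For $\eta_1$ large and $\epsilon$ small, continuity gives $\Theta\le C\epsilon_1$. So the solution is global and obeys the stated bound. As $|\partial_\eta h|\le C\epsilon\eta^{-2}$, the metric $g$ converges. Lemma \ref{l:mean} gives $\eta Z\to0$. Hence $\eta h^{0\mu}\to0$ uniformly and $\av\varrho\to0$, and the limit of $g$ has the stated form.

Consider a causal geodesic of $\tilde g$ with momentum covector $p_\mu$. Then $|p_0|\le C(a+|p_i|)$, and
\[
|dp_i/d\eta|\le C|\nabla h|\,|p_0|\le C\eta^{-2}(a+|p_i|).
\]
So $|p_i|\le C\eta$. The derivative of $\eta$ with respect to the affine parameter is $a^{-2}g^{0\mu}p_\mu$, which is therefore bounded. This proves completeness.

\subsubsection*{Step 3: Decay of the fluid}
Let $s_j\to\infty$. Along a subsequence, the translates $(q,w)(s_j+\cdot)$ converge in $C_{\rm loc}(\mathbb R;H^{k-1})$. The limit is $O(\epsilon)$ in $H^k$ and has $\av\varrho=0$. To identify its equations, we take limits of the translates in the sense of distributions. Since $\eta h^{0j}\to0$, the third term in \eqref{F} tends to zero. By \eqref{wave} and \eqref{S},
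\[
\eta^2\Delta_\gamma h^{00}-12\varrho=(\partial_s^2+3\partial_s)h^{00}+O_0(\eta^{-1}),
\]
and this also tends to zero. The limit therefore solves
\[
\gamma^\infty_{ij}(\cD w^j+w^j)+\kappa_*^2e^{q/3}\partial_iq+6\partial_i\Delta_{\gamma^\infty}^{-1}\varrho=0,\qquad \cD q+\dv w=0 .
\]
This is \eqref{fl} and \eqref{force} with $\mathsf G=\gamma^\infty$, $\mathsf b=0$ and $\cR\le C\epsilon\cF$. The proof of Proposition \ref{p:fluid}, with $k-1$ in place of $k$ and $\cW=0$, gives $\partial_sE\le-cE$. As $E$ is bounded on all of $\mathbb R$, it vanishes. So every such limit is zero, and $(q,w)\to0$ in $H^{k-1}$. \qed

\appendix
\section{Collapse of the Newtonian growing solutions}\label{s:dust}

System \eqref{dust} consists of transport equations with sources that lose no derivative in $H^{k-1}\times H^k$, and it is locally well posed in this space. For $\cF=\|q\|_{H^{k-1}}+\|w\|_{H^k}$, the commutator estimates of \S\ref{s:fluid} give
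\begin{equation}\label{tame}
\partial_\tau\cF\le C(\|q\|_{L^\infty})\,(1+\|\nabla w\|_{L^\infty})\,\cF .
\end{equation}

\begin{lemma}\label{l:dust}
A growing solution is determined by its amplitude $\varrho_1$. If $\varrho_1\ne0$, then
\[
e^{2\tau_*}\max\varrho_1\le\delta_c\qquad\text{and}\qquad \limsup_{\tau\to\tau_*}\,\max_{\Tb^3}\varrho=\infty .
\]
\end{lemma}
\begin{proof}
\emph{Irrotationality and uniqueness.} The mean $\av\varrho$ is conserved, so it vanishes. Hence $\av{\varrho_1}=0$. Along trajectories,
\[
|(\cD+1)\curl w|\le C|\nabla w|\,|\curl w| .
\]
Integrating from $-\infty$ and using \eqref{grow} gives $\curl w=0$. Then $w\cdot\nabla w$ is a gradient, so $\partial_\tau\av w=-\av w$, and thus $\av w=0$.

Let $(q',w')$ be the difference of two growing solutions with the same amplitude. By \eqref{grow},
\[
\mathsf e:=\|\nabla w'\|_{L^2}^2+6\|q'\|_{L^2}^2=o(e^{4\tau}).
\]
For very negative $\tau$, the computation in Step 2 of Proposition \ref{p:fluid} gives $\partial_\tau\mathsf e\le(4+Ce^{2\tau})\mathsf e$. Hence $\mathsf e=0$.

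\emph{The lifespan.} The matrix $\nabla w$ is symmetric, so the divergence of \eqref{dust} gives
\begin{equation}\label{ray}
\cD^2q+\cD q=|\nabla w|^2+6(e^q-1)\ge\tfrac13(\cD q)^2+6(e^q-1).
\end{equation}
With $f=e^q-1$ and $t=e^{3\tau}$, the case of equality is the reference ODE of \cite{Liu24},
\[
f''+\frac4{3t}f'-\frac2{3t^2}f(1+f)-\frac43\frac{f'^2}{1+f}=0 .
\]
For $\mathsf c>0$ it has the spherical collapse solution \cite{GG}
\[
e^{q_0}=\frac92\frac{(\zeta-\sin\zeta)^2}{(1-\cos\zeta)^3},\qquad \mathsf c\,e^{2\tau}=\frac35\Bigl(\frac34(\zeta-\sin\zeta)\Bigr)^{2/3},\qquad 0<\zeta<2\pi .
\]
This satisfies $e^{-2\tau}(q_0,\partial_\tau q_0)\to(\mathsf c,2\mathsf c)$ as $\tau\to-\infty$, and it blows up when $\mathsf c\,e^{2\tau}=\delta_c$.

Take $0<\mathsf c<\max\varrho_1$. By interpolation, the convergence in \eqref{grow} is uniform. So at some very negative time, $q>q_0$ and $\cD q>\partial_\tau q_0$ at a maximum point of $\varrho_1$. As a first order system for $(q,\cD q)$, \eqref{ray} is cooperative. Hence the two inequalities persist along the trajectory through that point, and $\mathsf c\,e^{2\tau_*}\le\delta_c$. Now let $\mathsf c\uparrow\max\varrho_1$.

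\emph{Blowup of the density.} Suppose that $q$ is bounded above on $[\tau_1,\tau_*)$. By \eqref{ray},
\[
\cD(e^\tau\cD q)\ge e^\tau(|\nabla w|^2-6).
\]
Integrate this twice along a trajectory. We find that $q$ is also bounded below, and that
\[
\int_{\tau_1}^{\tau_*}(\tau_*-\tau)\,|\nabla w|^2\,d\tau\le C
\]
uniformly over all trajectories. By the Cauchy--Schwarz inequality, along each trajectory
\[
\int_{\tau_1}^\tau|\nabla w|\,d\tau'\le C\Bigl(\log\frac{\tau_*-\tau_1}{\tau_*-\tau}\Bigr)^{1/2}\le C+\frac14\log\frac1{\tau_*-\tau}.
\]
Let $\mathsf J$ be the Jacobian matrix of the flow map starting at $\tau_1$. It satisfies
\[
\partial_\tau\mathsf J=(\nabla w)\mathsf J,\qquad \partial_\tau^2\mathsf J+\partial_\tau\mathsf J=-6(\nabla^2\Delta^{-1}\varrho)\,\mathsf J .
\]
The first equation gives $|\mathsf J|+|\mathsf J^{-1}|\le C(\tau_*-\tau)^{-1/4}$.

Let $\mathsf L(\tau)=\log(2+\sup_{[\tau_1,\tau]}\cF)$. Since $\varrho$ is bounded, the logarithmic estimate for singular integrals gives $\|\nabla^2\Delta^{-1}\varrho\|_{L^\infty}\le C\mathsf L$. The second equation then gives $|\partial_\tau\mathsf J|\le C\mathsf L$. Therefore
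\[
\|\nabla w\|_{L^\infty}\le C(\tau_*-\tau)^{-1/4}\,\mathsf L .
\]
Inserting this in \eqref{tame}, we get
\[
\mathsf L(\tau)\le C+C\int_{\tau_1}^\tau(\tau_*-\tau')^{-1/4}\,\mathsf L(\tau')\,d\tau' .
\]
By Gronwall's inequality, $\cF$ is bounded. So the solution extends beyond $\tau_*$, which contradicts maximality.
\end{proof}

\end{document}
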